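# Local connectivity of Kleinian deformation spaces holds generically and fails densely

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brock, Bromberg, Canary and Minsky proved that $AH(M)$ is locally connected at minimally parabolic points when $M$ has incompressible boundary. We remove the incompressibility hypothesis. We then show, for every $M$, that the hypothesis on parabolics cannot be relaxed to allow even one rank-one cusp: local connectivity fails on a dense subset of $\partial AH(M)$ consisting of such points. The same holds for every Bers slice of a closed surface. This proves a conjecture of those authors and a conjecture of Bromberg.

## 1. Introduction

Throughout, $M$ is a compact orientable hyperbolizable 3-manifold with a boundary component of genus at least two. Let $AH(M)$ be the space of conjugacy classes of discrete faithful representations $\pi_1M\to \mathrm{PSL}_2\mathbb C$. Its interior and boundary are taken in the variety of characters that are parabolic on $\mathbb Z^2$ subgroups. A point is *minimally parabolic* if it has no rank-one cusp. By work of Marden and Sullivan, the interior consists of the geometrically finite minimally parabolic points. The interior is dense in $AH(M)$ [NS, O1].

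Two components of the interior *bump* at $\rho$ if both closures contain $\rho$. A component *self-bumps* at $\rho$ if it meets every sufficiently small neighbourhood of $\rho$ in a disconnected set. If neither happens, $\rho$ is *uniquely approachable*. Self-bumping of a Bers slice is defined in the same way.

### Previous results

Brock, Bromberg, Canary and Minsky [BBCM, Theorem 1.1] proved that minimally parabolic points are uniquely approachable if $\partial M$ is incompressible. For general $M$ they excluded bumping at these points, but not self-bumping. They also treated quasiconformally rigid points for acylindrical manifolds, surface groups and Bers slices; see also Ohshika [O2]. With Lecuire [BBCLM], they extended the rigid case to all $M$ with incompressible boundary.

In the other direction, self-bumping occurs when $M$ contains a primitive essential annulus not homotopic into a boundary torus (McMullen [Mc2], Bromberg–Holt [BH]). Local connectivity fails for punctured torus groups (Bromberg [Br1]), and for certain relative deformation spaces and $AH(S\times I)$ (Magid [Ma1, Ma2]). These examples depend on the Anderson–Canary wrapping construction, which needs an essential annulus.

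Three problems recorded in the introduction of [BBCM] have, to my knowledge, remained open:

1. Bromberg's conjecture that no Bers slice of a closed surface has locally connected closure.
2. The conjecture that $AH(M)$ fails to be locally connected for every $M$ as above.
3. Whether a Bers slice, or $AH(M)$ for $M$ without primitive essential annuli, can self-bump at all.

### New results

**Theorem A.** *For every $M$, with compressible or incompressible boundary, every minimally parabolic point of $\partial AH(M)$ is uniquely approachable. In particular, $AH(M)$ is locally connected there.*

**Theorem B.** *For every $M$, the nonempty set $\partial AH(M)$ has a dense subset, consisting of geometrically finite groups with exactly one rank-one cusp, at each point of which $AH(M)$ is not locally connected and a component of its interior self-bumps.*

**Theorem C.** *Let $B_Y$ be any Bers slice of a closed surface of genus at least two. On a dense subset of $\partial B_Y$, the slice self-bumps and $\overline{B_Y}$ is not locally connected.*

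Theorem A contains the main theorem of [BBCM] and covers new cases such as the boundary of Schottky space. The points it applies to form a dense $G_\delta$ in $\partial AH(M)$. By Theorem B, its conclusion holds on no nonempty open subset of $\partial AH(M)$. Theorems B and C settle problems 1–3.

The proof of Theorem A follows the outline of [BBCM, §4]. The new step is Proposition 2.2, which adapts Canary's branched covers [C1], interpolation of surfaces as in [CM], and Bonahon's intersection estimate [Bo].

For Theorems B and C we use Bromberg's idea [Br1, Br2] of looking for a bounded component in a set of admissible cusp shapes. The geometric limits involved are of Kerckhoff–Thurston type [KT]. The new step is a construction of such a component, without wrapping, in a collar of any boundary surface of genus at least two.

## 2. Proof of Theorem A

Fix a minimally parabolic $\rho\in\partial AH(M)$ with quotient manifold $N$. By the tameness theorem of Agol and Calegari–Gabai, $N$ has a compact core $C$ with $N\setminus\operatorname{int}C=\partial C\times[0,\infty)$. Since $AH(M)$ depends only on $\pi_1M$, we may take $M=C$.

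Let $\mathcal T$ be the product of the Teichmüller spaces of the non-toroidal components of $\partial M$. Let $Q:\mathcal T\to\operatorname{int}AH(M)$ be the Ahlfors–Bers map, a covering onto one component of the interior.

Each non-toroidal component $S$ faces either a geometrically finite end, with conformal structure $\tau_S$, or a degenerate end, with a minimal filling ending lamination $\lambda_S$. By [Kl], $\lambda_S$ is a point of the Gromov boundary of the curve graph of $S$. A sequence of curves converges to it if and only if all its projective accumulation points are supported on $\lambda_S$.

For $X_n\in\mathcal T$, write $X_n\to\nu$ if:

- $X_n(S)\to\tau_S$ for each geometrically finite end;
- shortest geodesics of $X_n(S)$ converge to $\lambda_S$ for each degenerate end.

**Proposition 2.1.** *If $X_n\to\nu$, then $Q(X_n)\to\rho$.*

*Proof.* We use the following approximation theorem of Namazi–Souto [NS, Corollary 12.3], which rests on the Ending Lamination Theorem; see also [FPS, §2]. Suppose that $X_n(S)=\tau_S$ on the geometrically finite ends. On each degenerate end, suppose that $X_n(S)$ converges in Thurston's compactification to a projective lamination supported on $\lambda_S$. Suppose also that some curves $\alpha_n$ with $\ell_{X_n}(\alpha_n)/\ell_{X_1}(\alpha_n)\to0$ converge projectively to a lamination supported on $\lambda_S$. Then a subsequence of $Q(X_n)$ converges to $\rho$.

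In our situation, replacing the geometrically finite coordinates by $\tau_S$ changes $Q(X_n)$ by quasiconformal conjugacies with dilatation tending to $1$. This does not affect limits. On a degenerate end, let $\alpha_n$ be a shortest curve of $X_n(S)$. Its $X_n$-length is bounded and $\alpha_n\to\lambda_S$. So every Thurston limit of $X_n(S)$ has zero intersection with a measure on $\lambda_S$, and is therefore supported on $\lambda_S$. Thus every subsequence has a further subsequence to which the theorem applies. ∎

**Proposition 2.2.** *If $\rho_n\in\operatorname{int}AH(M)$ and $\rho_n\to\rho$, then for large $n$ we can write $\rho_n=Q(X_n)$ with $X_n\to\nu$.*

We use two facts from [C1] about a degenerate end $E=S\times[0,\infty)$, valid after enlarging $C$.

**(E1)** There are a constant $L$ and pants decompositions $P^k$ of $S$ whose curves are homotopic *within $E$* to closed geodesics of length at most $L$. As $k\to\infty$, these geodesics exit $E$ and the curves converge to $\lambda_S$.

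One takes bounded pants decompositions on simplicial hyperbolic surfaces exiting $E$. Because the homotopies lie in $E$, the geodesics are primitive, and distinct curves give distinct geodesics.

**(E2)** There is a complete 3-manifold $V$ of pinched negative curvature that contains $E$ isometrically, with frontier $S\times0$ incompressible in $V$. There is a map $V\to N$ that is the identity on $E$.

Here $V$ is the branched cover of [C1, §5]. If $S$ is incompressible in $C$, take $V=N$.

*Proof of Proposition 2.2.* Let $N_n$ be the quotient manifold of $\rho_n$, and let $\overline N_n$ be its compactification by the conformal boundary and by tori. Since $\rho$ is minimally parabolic, the convergence is strong [BBCM, §2.5]. So there are orientation-preserving embeddings $f_n$ of larger and larger compact subsets of $N$ into $N_n$. They induce $\rho_n\rho^{-1}$, and the pulled-back metrics converge smoothly on compact sets. In particular $f_n(C)$ is a compact core. We identify compact subsets of $N$ with their images.

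**Step 1: the complement of the core.** Let $W$ be a component of $\overline N_n\setminus\operatorname{int}C$. It is irreducible. By excision its frontier is a single component $S$ of $\partial C$, and $H_*(W,S)=0$. By duality, $S'=W\cap\partial\overline N_n$ is connected and has the same genus $g$ as $S$.

Let $\widetilde W$ be a component of the preimage of $W$ in the universal cover of $\overline N_n$. The same argument with group ring coefficients shows that the preimages $\widetilde S,\widetilde S'\subset\widetilde W$ are connected and
$$H_1(\widetilde S)\cong H_1(\widetilde W)\cong H_1(\widetilde S').$$
Both surfaces are planar, since they lie in boundaries of simply connected 3-manifolds. An essential simple closed curve on a planar surface is homologically nontrivial. The loop theorem therefore gives two conclusions:

- $S$ and $S'$ are incompressible in $W$;
- $S$ is compressible in $C$ if and only if $S'$ is compressible in $\overline N_n$.

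If $S$ is incompressible in $C$, van Kampen's theorem gives $\pi_1S=\pi_1W$, so $W$ is a product. This covers the tori.

We will show that every $W$ is a product for large $n$. Then $\rho_n=Q(X_n)$, where $X_n(S)$ is the conformal structure on $S'$ marked by the product structure.

**Step 2: geometrically finite ends.** Choose $C$ so that $S$ is smooth and strictly convex. It remains strictly convex in $N_n$ for large $n$, so the outward normal flow makes $W$ a product. The conformal structure at infinity is that of $\mathrm I((1+\mathsf A)\,\cdot\,,(1+\mathsf A)\,\cdot\,)$, where $\mathrm I$ is the induced metric and $\mathsf A$ is the shape operator. These tensors converge, so $X_n(S)\to\tau_S$.

**Step 3: setup for a degenerate end.** Let $E=S\times[0,\infty)$ be degenerate, and put $E_n=W\cap N_n$. Form $V_n$ from $V$ by replacing $E$ with $E_n$, interpolating the two metrics on $S\times[0,1]$. For large $n$, $V_n$ is complete with curvature at most $-\kappa^2$, for a fixed $\kappa>0$. By Step 1, the groups $\pi_1S$, $\pi_1S'$ and $\pi_1E_n$ inject into $\pi_1V_n$. Using the map $V\to N\to C\to N_n$ outside $E_n$, we get a map $V_n\to N_n$ that is the identity on $E_n$.

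Let $\alpha_n$ be a shortest geodesic on the conformal boundary component $S'$. Its length is bounded in terms of $g$. By [C2], a length bound on the conformal boundary gives a length bound for the corresponding curve on the convex core boundary. After increasing $L$, we may thus represent $\alpha_n$ by a loop $\alpha_n^1$ of length at most $L$ on the convex core boundary facing $S'$.

We may assume that $E$ lies in the interior of the convex core of $N$. Fixed points of loxodromic elements converge, so each $S\times[0,R]$ eventually lies in the interior of the convex core of $N_n$. Consequently, for every $R$, the loop $\alpha_n^1$ lies beyond $S\times R$ for large $n$.

**Step 4: $W$ is a product.** We may assume that $S$ is compressible in $C$. Call a loop in $V_n$ *good* if it is a closed geodesic, or a geodesic arc of length at most $L$ with coinciding endpoints. In the second case call its base point a *corner*. By the curvature bound, every nontrivial free homotopy class contains a good loop.

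Choose a path $\alpha_n=c_0,c_1,\dots,c_m$ in the curve graph of $S'$ with $c_m$ null-homotopic in $\overline N_n$. Choose good representatives $c_i^*$ in $V_n$, with $c_0^*$ based on $\alpha_n^1$. The loop $c_m^*$ cannot lie entirely beyond $S\times1$. Otherwise the map $V_n\to N_n$ would exhibit a null-homotopic geodesic loop in $N_n$.

Triangulate $S'$ with two vertices so that $c_i$ and $c_{i+1}$ are edges. Straighten it to a ruled simplicial surface $h_i:S'\to V_n$ through $c_i^*$ and $c_{i+1}^*$, as in [Bo, §1]. The induced metric has area at most $4\pi g/\kappa^2$. Away from the corners it is nonpositively curved, with cone angles at least $2\pi$.

Fix $\epsilon<1$ below the Margulis constant, and call a point of $E$ *thick* if its injectivity radius in $N$ is at least $\epsilon$. Fix $R_0>1$ with $d(S\times1,S\times R_0)>1$. Suppose that $n$ is large, and that $h_i(x)$ is a thick point of a fixed $S\times[R_0,R]$ at distance more than $L+1$ from the corners.

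Then the $\epsilon/4$-ball about $x$ is an embedded disc, so it has area at least $\pi\epsilon^2/16$. Indeed, a simple geodesic loop at $x$ of length at most $\epsilon/2$ would be trivial in $V_n$, and so would bound a disc in $S'$. That disc contains no corner, because each corner lies on an essential loop missing its boundary. This contradicts Gauss–Bonnet.

It follows that the image of $h_i$ contains a uniformly bounded number of thick points of $S\times[R_0,R]$ that are mutually $2L+3$ apart. The thin part of $E$ lies in a locally finite union of disjoint compact tubes. Hence, for any $R$, every path crossing $S\times[R,R']$ contains arbitrarily many separated thick points if $R'$ is large enough. So we can fix $R_0<R_1<R_2$ such that, for large $n$, no $h_i$ crosses $S\times[R_0,R_1]$ or $S\times[R_1,R_2]$.

The union of the images of the $h_i$ is connected and contains $c_0^*$ and $c_m^*$. Thus some $h_i$ meets $S\times R_1$, and therefore lies in $S\times[R_0,R_2]$. So $\pi_1S'$ is conjugate into $\pi_1S$, and onto it because the genera agree. Disjoint homotopic incompressible surfaces in an irreducible manifold cobound a product [W, §5]. Hence $W$ is a product.

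**Step 5: $\alpha_n\to\lambda_S$.** Regard $\alpha_n$ as a curve on $S$. Fix a hyperbolic metric on $S$ with length function $\ell$, and choose $\gamma_k\in P^k$. We claim that there is a constant $K$ such that, for each large $k$,
$$i(\gamma_k,\alpha_n)\le K\,\ell(\alpha_n)\qquad\text{for all sufficiently large }n.\tag{1}$$

Fix $k$ and $R$ so that the 2-neighbourhood of the geodesic $\gamma_k^*$ lies in $S\times(1,R)$. Take $n$ so large that $f_n$ is 2-bilipschitz on $S\times[0,R]$ and $\alpha_n^1$ lies beyond it. Extend the product structure over $E_n$. Let $\alpha_n^0\subset S\times0$ be the representative that is geodesic for the fixed metric on $S$.

In the universal cover of $V_n$, fix a component $\mathbb H^2\times[0,\infty)$ of the preimage of $E_n$. Lift $\alpha_n^0$ and $\alpha_n^1$ to lines in it invariant under the same element $\alpha\in\pi_1S$. Joining corresponding points by geodesics gives an $\alpha$-invariant strip $Z$. Normal Jacobi fields along the rulings satisfy $|J|''\ge\kappa^2|J|$, so
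$$\operatorname{area}(Z/\alpha)\le\kappa^{-1}\big(\operatorname{length}(\alpha_n^0)+L\big)\le K_1\ell(\alpha_n),$$
with $K_1$ independent of $k$ and $n$.

Consider the lifts of $\gamma_k^*$ to $\mathbb H^2\times[0,\infty)$ whose endpoints in $\partial\mathbb H^2$ link those of $\alpha$. They form $i(\gamma_k,\alpha_n)$ orbits under $\langle\alpha\rangle$. In the metric of $N$, the radius-one tube about each lift has the form $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dt^2$.

Every line $\{r,\theta\text{ constant}\}$ in such a tube meets $Z$. To see this, homotope $Z$ equivariantly to $\operatorname{axis}(\alpha)\times[0,R]$, keeping its boundary out of $\mathbb H^2\times(0,R)$. The line has mod 2 intersection number one with the final strip. Both ends of the line avoid the homotopy, because the homotopy is $\alpha$-cocompact.

Projection of the tube to the $(r,\theta)$-disc is 1-Lipschitz in the metric of $N$. So $Z$ has area at least $\pi/4$ in each tube. By the Margulis lemma, at most $K_2=K_2(L)$ axes of elements of translation length at most $L$ meet any unit ball. Hence no point lies in more than $K_2$ tubes, and
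$$\tfrac\pi4\, i(\gamma_k,\alpha_n)\le K_2\operatorname{area}(Z/\alpha).$$
This proves (1).

Let $\mu$ be any limit of $\alpha_n/\ell(\alpha_n)$ in measured lamination space. By (1), $i(\gamma_k,\mu)\le K$ for all large $k$. Since $\ell(\gamma_k)\to\infty$, the lamination $\mu$ has zero intersection with a measure on $\lambda_S$. So it is supported on $\lambda_S$, and $\alpha_n\to\lambda_S$. ∎

*Proof of Theorem A.* Let $\rho_n,\rho_n'\to\rho$ be sequences in the interior. By Proposition 2.2 they eventually equal $Q(X_n)$ and $Q(X_n')$, with $X_n,X_n'\to\nu$. Join $X_n$ to $X'_n$ by a Teichmüller geodesic in each factor.

Shortest curves along a Teichmüller geodesic stay uniformly close to a curve graph geodesic between the shortest curves of its endpoints [MM]. So any choice of points $Z_n$ on our paths satisfies $Z_n\to\nu$. By Proposition 2.1, the $Q$-images of the paths shrink to $\rho$.

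Thus every open neighbourhood $U$ of $\rho$ contains an open neighbourhood $U'$ such that $U'\cap\operatorname{int}AH(M)$ lies in a single component $O$ of $U\cap Q(\mathcal T)$. The neighbourhood $U'\cup O$ meets the interior exactly in the connected set $O$. It is itself connected, because $O$ is dense in it. ∎

## 3. A criterion for failure of local connectivity

Call a representation *Kleinian* if its image is discrete and torsion-free. It need not be faithful. We use the following consequence of [JK].

**(JK)** If Kleinian representations of a finitely generated group converge to a representation with non-abelian image, then the limit is Kleinian.

For a parabolic $A=\pm(I+X)$ with $X$ nilpotent, put $A^s=I+sX$ for $s\in\mathbb C$. These elements form the centralizer of $A$ in $\mathrm{PSL}_2\mathbb C$.

Let $F$ be the free group on $a,b_1,b_2$. Let $\eta$ be a representation of $F$ such that $\eta(a)$ is parabolic and does not commute with $\eta(b_1)$. Define $\eta^s$ by
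$$\eta^s(a)=\eta(a),\qquad \eta^s(b_i)=\eta(b_i)\,\eta(a)^s.$$
We say that $\eta$ is **trapped** if there is a bounded open set $D\subset\mathbb C$ containing $0$ such that $\eta^s$ is not Kleinian for any $s\in\partial D$.

**Lemma 3.1.** *Let $\rho_n\to\rho$ be discrete faithful representations of $\pi_1M$, and let $\iota:F\to\pi_1M$ be a homomorphism. Suppose that $A=\rho(\iota a)$ is parabolic and that $\rho_n(\iota a)^n\to T$. Suppose that*
$$\eta:\quad a\mapsto A,\qquad b_i\mapsto\rho(\iota b_i)\,T$$
*is trapped. Then $\rho$ has a neighbourhood $U$ in $AH(M)$ such that, for large $n$, no connected subset of $U$ contains both $\rho$ and $\rho_n$.*

*Proof.* Otherwise, along a subsequence, there are connected sets $C_n$ containing $\rho$ and $\rho_n$ and shrinking to $\rho$. By normalizing three loxodromic fixed points, we lift a neighbourhood of $\rho$ continuously to representations. Define
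$$\Phi_n:C_n\to\mathrm{PSL}_2\mathbb C,\qquad \Phi_n(\sigma)=\sigma(\iota a)^n\rho_n(\iota a)^{-n}.$$
Then $\Phi_n(\rho_n)=1$ and $\Phi_n(\rho)\to\infty$. In the one-point compactification of $\mathrm{PSL}_2\mathbb C$, the closures of the sets $\Phi_n(C_n)$ subconverge to a continuum containing $1$ and $\infty$.

Let $\Phi=\lim\Phi_n(\sigma_n)$ be a finite point of this continuum. Then $\sigma_n(\iota a)^n\to\Phi T$ and $\sigma_n(\iota a)\to A$, so $\Phi T$ commutes with $A$. So does $T$, and hence $\Phi=A^s$ for some $s$.

The continuum therefore lies in the sphere $\{A^s\}\cup\{\infty\}$, and it must contain a point $A^s$ with $s\in\partial D$. For the corresponding $\sigma_n$, the Kleinian representations
$$a\mapsto\sigma_n(\iota a),\qquad b_i\mapsto\sigma_n(\iota(b_ia^n))$$
converge to $\eta^s$. This contradicts (JK). ∎

### Dehn filling

Suppose a rank-two cusp has a basis $c,t_c$. *Filling with coefficient $n$* means the Dehn filling that imposes $t_c=c^n$. We use the following form of the filling theorem. It goes back to Bonahon–Otal, Comar, Hodgson–Kerckhoff, Bromberg and Brock–Bromberg; see [Ma2, Theorem 1.2] and [FPS, Theorem 1.3].

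**(DF)** Let $\widehat N$ be geometrically finite without rank-one cusps, with holonomy $\hat\rho$. Fill some of its cusps with coefficients whose absolute values tend to infinity as $k\to\infty$. For large $k$ the filled manifolds are geometrically finite without rank-one cusps, have the same conformal boundary as $\widehat N$, and have geodesic core curves. After conjugation, their holonomies $\hat\rho_k$, viewed as representations of $\pi_1\widehat N$, converge to $\hat\rho$. Their images converge geometrically to the image of $\hat\rho$.

The next lemma is a form of Thurston's Dehn filling equation.

**Lemma 3.2.** *Let $H_k\to H$ in $\mathrm{SL}_2\mathbb C$, with $H$ parabolic of trace $2$. Let $n=n_k$ be integers with $|n|\to\infty$, and let $w\in\mathbb C$. Consider the condition*
$$\operatorname{tr}H_k=2\cos\frac\pi n-\frac{2\pi^2}{n^3}\big(w+o(1)\big).\tag{2}$$

*(a) If (2) holds, then $H_k^n\to H^w$ in $\mathrm{PSL}_2\mathbb C$.*

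*(b) In (DF), suppose a cusp with $\hat\rho(c)=H$ and $\hat\rho(t_c)=H^w$ is filled with coefficient $n$. Then the lifts $H_k\to H$ of $\hat\rho_k(c)$ satisfy (2).*

*Proof.* Write $H_k=\exp X_k$, where $X_k\to H-I$ has eigenvalues $\pm ix_k$ and $x_k\to0$. By Taylor expansion, (2) is equivalent to $\pm x_k=\pi/(n-w_k)$ with $w_k\to w$. In that case $H_k^n=-\exp(w_kX_k)$, which proves (a).

For (b), $H_k$ is loxodromic, and commutation gives $\hat\rho_k(t_c)=\pm\exp(w_kX_k)$ with $w_k\to w\notin\mathbb R$. The filling relation gives $(n-w_k)x_k=\pi j_k$ for a nonzero integer $j_k$. So $\pm\exp(\zeta X_k)$ lies in the image of $\hat\rho_k$ for every
$$\zeta\in\mathbb Z+\mathbb Z\,(n-w_k)/j_k.$$
If $|j_k|\ge2$, this lattice contains a point with $0\le\operatorname{Re}\zeta\le1$ and $\operatorname{Im}\zeta/\operatorname{Im}w_k\in[\frac13,\frac23]$. If that happened infinitely often, the geometric limit would contain some $H^\zeta$ outside the cusp group $\langle H,H^w\rangle$. Hence $|j_k|=1$ for large $k$. ∎

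## 4. Construction of trapped representations

Let $S$ be a component of $\partial M$ of genus at least two. An *$S$-cusp* is a geometrically finite structure on $\operatorname{int}M$ whose rank-one cusps correspond exactly to the curves of a pants decomposition of $S$.

**Theorem 4.1.** *Every neighbourhood of an $S$-cusp $\rho_0$ contains a geometrically finite point $\rho$, with exactly one rank-one cusp, for which there is a sequence $\rho_n\to\rho$ satisfying the conclusion of Lemma 3.1. The $\rho_n$ lie in a single component of $\operatorname{int}AH(M)$. They have the same conformal structures as $\rho_0$ on $\partial M\setminus S$.*

The proof occupies this section.

### 4.1. A link in a collar of $S$

Let $\Sigma$ be $\mathbb R^2/\mathbb Z^2$ with small discs about $(\pm\frac14,\frac12)$ removed, based at the origin. Let $a$ and $b_1$ be the horizontal and vertical unit loops. Let $b_2$ run right to $(\frac12,0)$, once around vertically, and back left. These loops identify $\pi_1\Sigma$ with $F$. We use the same letters for the corresponding simple closed curves.

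Put $e=[a,b_1]$. Both $\{a,e\}$ and $\{b_1,b_2\}$ are pants decompositions of $\Sigma$. Cutting $\Sigma$ along $b_2$ gives a four-holed sphere $\Sigma'$, with boundary loops
$$g_1=b_1b_2^{-1},\qquad g_2=b_2,\qquad g_3=a^{-1}b_2^{-1}a,\qquad g_4=g_3^{-1}b_1^{-1}.$$
They satisfy $g_1g_2g_3g_4=1$ and $g_1g_2=b_1$. Let
$$\delta=g_1g_3^{-1}g_2g_3.$$
This is the image of $b_1$ under a Dehn twist about $g_2g_3$. So it is a nonperipheral simple closed curve in $\Sigma'$, different from $b_1$.

Embed $\Sigma$ essentially in $S$; in genus two its complement is an annulus. Let $\omega$ consist of the isotopy classes of $\partial\Sigma$ and a pants decomposition of the complement. Put
$$P_1=\omega\cup\{a,e\},\qquad P_2=\omega\cup\{\delta,b_2\}.$$
Let $P_0$ be the pants decomposition pinched in $\rho_0$. After moving $\Sigma$ and $\omega$ by a high power of a pseudo-Anosov map, we may assume that $P_0$ and $P_1$ share no curve.

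Write $M=M_0\cup(S\times[0,5])$, where $M_0$ is a copy of $M$ and $S\times5\subset\partial M$. Define the link
$$\mathcal L=(P_0\times1)\cup(P_1\times2)\cup(\{b_1,b_2\}\times3)\cup(\delta\times4).$$

Cut $\widehat N=\operatorname{int}M\setminus\mathcal L$ along the thrice-punctured spheres in
$$(S\setminus P_0)\times1,\quad (S\setminus P_1)\times2,\quad (\Sigma\setminus(b_1\cup b_2))\times3,\quad (\Sigma'\setminus\delta)\times4,$$
bending the ends along $\partial\Sigma$ and $\partial\Sigma'$ down to $\mathcal L$. We obtain five pared manifolds:

1. $M$, with parabolic locus $P_0$ and the boundary tori;
2. $S\times I$, with $P_0$ below and $P_1$ above;
3. $\Sigma\times I$, with $a,e$ below, $b_1,b_2$ above, and $\partial\Sigma\times I$;
4. $\Sigma'\times I$, with $b_1$ below, $\delta$ above, and $\partial\Sigma'\times I$;
5. $S\times I$, with $P_2$ below.

Give the first piece the structure $\rho_0$. Give the others geometrically finite structures, using Thurston's hyperbolization theorem. All the thrice-punctured spheres are realized as totally geodesic boundary components of convex cores. Remove the ends beyond them and glue by isometries. If $\rho_0$ is a thrice-punctured sphere group, the first piece has zero thickness, which does not affect the gluing.

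Around each link component, horospherical annuli of equal circumference close up to a Euclidean torus. So $\widehat N$ acquires a complete geometrically finite structure without rank-one cusps. Its holonomy $\hat\rho$ restricts to $\rho_0$ on $\pi_1M_0$, and its conformal structures on $\partial M\setminus S$ are those of $\rho_0$.

For each link component $c$, use the basis consisting of its level longitude $c$ and a meridian $t_c$. Filling with an integer coefficient amounts to cutting along a level surface and regluing by a power of a Dehn twist. So filling all components gives $M$ again, by a homeomorphism that is the identity on $M_0$.

### 4.2. Two matrix computations

Put
$$B=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad U_z=\begin{pmatrix}1+2z&-2z^2\\2&1-2z\end{pmatrix}.$$
Direct calculation gives $B^wU_zB^{-w}=U_{z+2w}$ and $BU_0^{-1}=-U_1$, together with
$$\operatorname{tr}(U_yU_z^{\pm1})=2\mp4(z-y)^2,\qquad \operatorname{tr}(U_1U_zU_0U_z^{-1})=2-4(2z^2-2z+1)^2.\tag{3}$$

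Suppose that $U$ has trace $2$, does not commute with $B$, and $BU^{-1}$ is parabolic. Since $\operatorname{tr}(BU^{-1})=2-2U_{21}$, we get $U_{21}=2$. So $U=U_z$ for some $z$.

**The third piece.** Let $j:F\to\pi_1\widehat N$ be induced by the inclusion of $\Sigma\times\frac52$, and put $\eta_\infty=\hat\rho\circ j$. This is the holonomy of the third piece. It is faithful, and $a,e,b_1,b_2,g_1,g_4$ are parabolic.

Lift $\eta_\infty$ to $\mathrm{SL}_2\mathbb C$ so that $a,b_1,b_2$ have trace $2$. By the observation above we can normalize so that
$$\eta_\infty(b_1)=B,\qquad\eta_\infty(b_2)=U_0,\qquad\eta_\infty(g_3^{-1})=U_x$$
for some $x\in\mathbb C$. Write
$$A=\eta_\infty(a)=\begin{pmatrix}p&q\\r&2-p\end{pmatrix}.$$
Faithfulness gives $q,r\ne0$. The parabolic $[A,B]$ has trace $2+4r^2$, so $r^2=-1$. The lower left entry of $A^{-1}U_0A=U_x$ is $2p^2$, so $p=\pm1$. The determinant gives $qr=-(p-1)^2$, and hence $p=-1$ and $q=4r$.

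Therefore the numbers $c_i=\operatorname{tr}\big(\eta_\infty(b_i)(A-I)\big)$ satisfy
$$c_1=2r\neq0,\qquad c_2=2q=4c_1.\tag{4}$$

**The fourth piece.** Write $\hat\rho(t_{b_i})=\eta_\infty(b_i)^{w_i}$, where $w_i\notin\mathbb R$. With a suitable orientation of $t=t_{b_1}$, the inclusion of $\Sigma'\times\frac72$ sends
$$g_1\mapsto j(g_1),\qquad g_2\mapsto j(g_2),\qquad g_3\mapsto t\,j(g_3)\,t^{-1}.$$
So the holonomy of the fourth piece sends $g_1,g_2,g_3^{-1}$ to $U_1,U_0,U_{z_0}$ in $\mathrm{PSL}_2\mathbb C$, where
$$z_0=x+2w_1.$$
Since $\delta$ is parabolic there, (3) gives $2z_0^2-2z_0+1\in\{0,\pm1\}$. Faithfulness excludes $z_0=0$ and $z_0=1$. The remaining roots are $(1\pm i)/2$ and $(1\pm i\sqrt3)/2$. In every case,
$$\operatorname{Re}z_0=\tfrac12,\qquad\tfrac12\le|\operatorname{Im}z_0|<1.\tag{5}$$

### 4.3. The trap

Since $\operatorname{Im}w_2\ne0$, we can fix a nonzero integer $R$, of suitable sign and size, such that
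$$h=\operatorname{Im}z_0-\frac{\operatorname{Im}w_2}{2R^3}$$
has the same sign as $\operatorname{Im}z_0$ and satisfies $|\operatorname{Im}z_0|<|h|<1$.

Fill every component of $\mathcal L$ except $a\times2$. Use coefficient $Rk$ on $b_2\times3$ and coefficient $k$ on all the others. By (DF), for large $k$ we obtain a hyperbolic manifold $\widehat N_k$ with holonomy $\hat\rho_k\to\hat\rho$. Put $\eta_k=\hat\rho_k\circ j$. Then $\eta_k\to\eta_\infty$, and $\eta_k(a)$ is parabolic.

**Proposition 4.2.** *The representation $\eta_k$ is trapped for all large $k$.*

*Proof.* Choose lifts to $\mathrm{SL}_2\mathbb C$ converging to our lift of $\eta_\infty$. The traces of the $b_i$ are affine in $s$:
$$\operatorname{tr}\eta_k^s(b_i)=\operatorname{tr}\eta_k(b_i)+c_{i,k}\,s,\qquad c_{i,k}\to c_i.$$
Introduce a coordinate $z$ by
$$s=-\frac{\pi^2(z-z_0)}{c_1k^3},$$
and write $\eta_{k,z}=\eta_k^s$. Then $\eta_{k,z}\to\eta_\infty$ uniformly for bounded $z$. By Lemma 3.2(b) and (4),
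$$\operatorname{tr}\eta_{k,z}(b_1)=2\cos\frac\pi k-\frac{2\pi^2}{k^3}\Big(w_1+\frac{z-z_0}{2}+o(1)\Big),\tag{6}$$
$$\operatorname{tr}\eta_{k,z}(b_2)=2\cos\frac\pi{Rk}-\frac{2\pi^2}{k^3}\Big(\frac{w_2}{R^3}+2(z-z_0)+o(1)\Big).\tag{7}$$
Each $o(1)$ is an affine function of $z$ whose coefficients tend to zero. We now surround $z_0$ by non-Kleinian parameters.

*One side.* By (7), the trace of $b_2$ is real along a line $l_k$ that converges to $\{\operatorname{Im}z=h\}$. On any bounded part of $l_k$ this trace equals $2-\pi^2/(Rk)^2+O(k^{-3})$. So $\eta_{k,z}(b_2)$ is elliptic there for large $k$, and $\eta_{k,z}$ is not Kleinian.

*The other sides.* Fix $h'$ with $|h|<h'<1$. Let $J$ be the compact set consisting of:

- the segments $\{m+iy:\frac14\le|y|\le h'\}$ for $m=0,1$;
- the real segment $[\frac14,\frac34]$;
- the circles $|z-m|=\frac14$ for $m=0,1$.

For $z\in J$, the non-abelian group $\langle U_0,U_1,U_z\rangle$ is not both discrete and torsion-free. By (3), $U_mU_z^{-1}$ is elliptic on the vertical segments, and $U_0U_z$ is elliptic on the real segment. On the circles, conjugate $U_m$ to the unit translation. Then the lower left entry of $U_z$ becomes $-4(z-m)^2$, which has modulus $\frac14$. So the group is not discrete, by Shimizu's lemma.

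We claim that, for large $k$, no $\eta_{k,z}$ with $z\in J$ is Kleinian. Otherwise, along a subsequence, $\eta_{k,z_k}$ is Kleinian and $z_k\to z\in J$. By (6) and Lemma 3.2(a),
$$\eta_{k,z_k}(b_1)^k\to B^{\,w_1+(z-z_0)/2}=B^{(z-x)/2}.$$
So the images of the three elements $g_2$, $g_1$ and $b_1^kg_3^{-1}b_1^{-k}$ converge in $\mathrm{PSL}_2\mathbb C$ to $U_0$, $U_1$ and $U_z$. This contradicts (JK).

Finally, take the open quadrilateral bounded by $\operatorname{Re}z=0$, $\operatorname{Re}z=1$, the real axis and $l_k$. Remove the closed discs of radius $\frac14$ about $0$ and $1$. For large $k$ the resulting bounded open set contains $z_0$, by (5) and the choice of $h$. Its boundary lies in the union of $J$ and a bounded part of $l_k$. Since $z_0$ corresponds to $s=0$, the representation $\eta_k$ is trapped. ∎

### 4.4. Proof of Theorem 4.1

Fix a large $k$ and put $\rho=\hat\rho_k|_{\pi_1M_0}$. The manifold $\widehat N_k$ is $\operatorname{int}M$ with one level curve removed, so
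$$\pi_1\widehat N_k=\pi_1M_0*_{\langle a\rangle}\langle a,t_a\rangle.$$
Thus $\rho\in AH(M)$. By (DF), we can make $\rho$ as close to $\rho_0$ as we wish by choosing $k$ large.

By a theorem of Thurston, finitely generated subgroups of geometrically finite groups of infinite covolume are geometrically finite. So $\rho$ is geometrically finite. The amalgam shows that its maximal parabolic subgroups are, up to conjugacy, $\langle a\rangle$ and the torus groups of $M$. So it has exactly one rank-one cusp.

Now fill the remaining link component with coefficient $n$, and let $\rho_n$ be the resulting holonomy on $\pi_1M_0$. By (DF), for large $n$ these are geometrically finite minimally parabolic structures on $M$. They lie in one component of the interior and have the required conformal structures on $\partial M\setminus S$. Moreover $\rho_n\to\rho$.

Isotope the link component $a\times2$ up to height $2.2$. After the other fillings, $\Sigma\times2.1$ lies in a submanifold that deformation retracts to $M_0$. Its inclusion defines a homomorphism $\iota:F\to\pi_1M_0$. Each $b_i$ crosses $a$ once, in the same direction. So, with a suitable base point and orientation of $t_a$, we have in $\pi_1\widehat N_k$
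$$j(a)=\iota(a),\qquad j(b_i)=\iota(b_i)\,t_a.$$
The filling relation gives $\rho_n(\iota a)^n\to T=\hat\rho_k(t_a)$. The representation $\eta$ of Lemma 3.1 is therefore $\eta_k$, which is trapped by Proposition 4.2. Lemma 3.1 completes the proof. ∎

## 5. Proofs of Theorems B and C

Let $\rho$, $\rho_n$ and $U$ be as in Theorem 4.1 and Lemma 3.1. Any subspace of $AH(M)$ containing $\rho$ and the $\rho_n$ fails to be locally connected at $\rho$.

Also, let $\mathcal B$ be a component of the interior, or a Bers slice, containing the $\rho_n$. Then $U'\cap\mathcal B$ is disconnected for every neighbourhood $U'\subset U$ of $\rho$. Otherwise $(U'\cap\mathcal B)\cup\{\rho\}$ would be a connected subset of $U$ containing $\rho$ and almost all $\rho_n$. So $\mathcal B$ self-bumps at $\rho$. It remains to prove density.

*Proof of Theorem C.* Maximal cusps are dense in $\partial B_Y$ by McMullen [Mc1]. Each is an $S$-cusp for one boundary component of $S\times I$, with conformal structure $Y$ on the other. For such a cusp, Theorem 4.1 gives $\rho_n\in B_Y$, and hence $\rho\in\partial B_Y$. ∎

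*Proof of Theorem B.* The boundary of $AH(M)$ is nonempty. Otherwise $AH(M)$ would contain a positive-dimensional irreducible component of the character variety. On it some regular function $\operatorname{tr}^2\gamma$ would be nonconstant and omit $(0,4)$, which is impossible.

Minimally parabolic points are dense in $\partial AH(M)$; compare [CH, Lemma 4.2]. Indeed, the character variety is a complex manifold near $AH(M)$. From a small ball about a boundary point, remove the countably many proper analytic sets $\{\operatorname{tr}^2\gamma=4\}$, where $\gamma\ne1$ lies in no $\mathbb Z^2$ subgroup. What remains is connected and dense in the ball. It meets both the interior and the complement of $AH(M)$, so it meets the boundary.

By Theorem 4.1 it now suffices to approximate each minimally parabolic $\rho_*\in\partial AH(M)$ by $S$-cusps. Use the notation of Section 2 for $\rho_*$, identifying $M$ with its core. Since $\rho_*$ is not an interior point, some component $S$ faces a degenerate end. Take $P^k$ as in (E1).

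The curves of $P^k$ are represented by distinct primitive closed geodesics. So each generates a maximal cyclic subgroup of $\pi_1M$, no two have conjugate nontrivial powers, and none has a nontrivial power conjugate into a torus group. Hence $P^k$ and the boundary tori define a pared structure on $M$.

Choose $X_k\to\nu$ such that the curves of $P^k$ are the shortest curves of $X_k(S)$. By hyperbolization and Ahlfors–Bers theory, there is an $S$-cusp $\sigma_k$ that pinches $P^k$ and has the conformal structures of $X_k$ on $\partial M\setminus S$.

As in §4.1, glue to it the piece $S\times I$ with $P^k$ parabolic below and conformal structure $X_k(S)$ above. Fill the resulting cusps along $P^k$ with coefficient $n$. By (DF), we get points $Q(X_{k,n})$ converging to $\sigma_k$ as $n\to\infty$, where $X_{k,n}$ differs from $X_k$ only by Dehn twists about $P^k$.

For every choice of $n(k)$ we still have $X_{k,n(k)}\to\nu$. So $Q(X_{k,n(k)})\to\rho_*$ by Proposition 2.1. Letting $n(k)$ grow fast enough, we conclude that $\sigma_k\to\rho_*$. ∎
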